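\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CR}{\mathcal R}
\newcommand{\wto}{\rightsquigarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The span of Cat states]{Reflected entropies and the entanglement span of Cat states}
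\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bennett, Popescu, Rohrlich, Smolin and Thapliyal proposed to measure multipartite entanglement by asymptotically reversible conversion into standard states. The natural candidates, the Cat (GHZ) states of the subsets of the parties, are known not to suffice. We determine exactly which pure states they generate, for any number of parties and all local dimensions. The proof rests on a conservation law: reversible conversions preserve the entropies of all iterated canonical purifications. For three parties the criterion is the vanishing of the Markov gap.
\end{abstract}

\subjclass[2020]{Primary 81P42; Secondary 81P45, 94A17}
\maketitle

\section{Introduction}
C. H. Bennett, H. J. Bernstein, S. Popescu and B. Schumacher \cite{BBPS} showed that many copies of a bipartite pure state can be turned into EPR pairs and back, by local operations and classical communication (LOCC), with asymptotically no loss. Bennett, Popescu, D. Rohrlich, J. A. Smolin and A. V. Thapliyal \cite{BPRST} set up the corresponding theory for a finite set $M$ of parties. The obvious units are now the \emph{Cat states}
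\[\Gamma_T=\frac{1}{\sqrt2}\left(\ket{0}^{\otimes T}+\ket{1}^{\otimes T}\right),\qquad T\subset M,\quad |T|\geq 2,\]
which are EPR pairs for $|T|=2$ and GHZ states for $|T|=3$. Write $\approx$ for asymptotically reversible conversion under LOCC (Definition \ref{conversion}). A pure state $\psi$ lies in the \emph{span of the Cat states} if
\begin{equation}\label{span}
\psi\approx\bigotimes_{|T|\geq 2}\Gamma_T^{\otimes x_T}
\end{equation}
for some real numbers $x_T\geq 0$. For two parties every state does. For more parties the following question runs through the early literature.

\begin{ques}\label{question}
Which pure states lie in the span of the Cat states?
\end{ques}

Examples on both sides and some necessary conditions are known.
\begin{itemize}
\item States with a multipartite Schmidt decomposition lie in the span \cite{BPRST}. G. Vidal, W. D\"ur and J. I. Cirac \cite{VDC} found tripartite states that are equivalent to a combination of GHZ states and EPR pairs.
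\item N. Linden, Popescu, Schumacher and M. Westmoreland \cite{LPSW} obtained a conservation law from the relative entropy of entanglement, and showed that GHZ states are not equivalent to EPR pairs. In general this law involves a limit over many copies, which is hard to evaluate. E. Galv\~ao, M. B. Plenio and S. Virmani \cite{GPV} used it to place some three-qubit states outside the span, under an additivity conjecture.
\item S. Wu and Y. Zhang \cite{WZ} gave a four-party state outside the span. A. Ac\'in, Vidal and Cirac \cite{AVC} gave a tripartite one.
\item Two recent preprints \cite{P1,P2} prove that no finite set of states reversibly generates all three-qubit states.
\item C. Akers and P. Rath \cite{AR} used the reflected entropy of S. Dutta and T. Faulkner \cite{DF} to show that holographic states are not close to states built from bipartite entanglement. Y. Zou, K. Siva, T. Soejima, R. Mong and M. Zaletel \cite{ZSSMZ} classified the tripartite states whose reflected entropy equals their mutual information. These results concern single copies and local unitaries.
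\end{itemize}
To our knowledge, no necessary and sufficient condition has been given, even for three parties. In this paper we answer Question \ref{question} in general.

\subsection{Cascade states}
Attach a variable $z_T$ with finitely many values to each non-empty subset $T\subset M$, and think of it as known to the parties in $T$. For $z=(z_T)$ put
\[z_{>T}=(z_U)_{U\supsetneq T},\qquad z|_i=(z_T)_{T\ni i}.\]

\begin{defn}
A \emph{cascade law} is a probability distribution of the form
\[P(z)=\prod_{T}p_T(z_T\mid z_{>T}),\]
where each $p_T$ is a conditional probability distribution. The associated \emph{cascade state} is
\[\psi_P=\sum_z\sqrt{P(z)}\ \bigotimes_{i\in M}\ket{\,z|_i\,}.\]
\end{defn}

Thus the variable shared by $T$ is drawn from a distribution that depends only on the variables shared by larger sets. We write $Z_T$ for the corresponding random variables.

\begin{thm}\label{main}
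A pure state lies in the span of the Cat states if and only if it is locally isometric to a cascade state. The exponents in \eqref{span} are then unique, and are given by
\[x_T=H(Z_T\mid Z_{>T}).\]
\end{thm}

In particular, membership in the span can be read off from a single copy of the state.

\subsection{Reflected entropies and conservation laws}
Let $\rho_K$ be the marginal of $\psi$ on a subset $K\subset M$. The operator $\rho_K^{1/2}$, viewed as a vector, is a pure state on two copies of $K$, called the canonical purification of $\rho_K$. One can repeat this construction, merge parties along the way, and finally take the entropy of a subset of the resulting parties. We call any function of $\psi$ obtained in this way a \emph{reflected entropy}. Such iterations were considered in holography in \cite{BC,CQZ}.

The following conservation law needs much less than reversibility. Write $\Psi\wto\Phi$ if separable operations convert $\Psi$ into $\Phi$ with a fidelity that does not decay exponentially in the number of copies. Here $\Psi$ and $\Phi$ are formal products of states with real exponents, as in \eqref{span}.

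\begin{thm}\label{conservation}
Let $\Psi$ and $\Phi$ have the same one-party entropies, and suppose that $\Psi\otimes\Upsilon\wto\Phi\otimes\Upsilon$ for some formal product $\Upsilon$. Then $f(\Psi)=f(\Phi)$ for every reflected entropy $f$. This applies in particular when $\Psi\approx\Phi$.
\end{thm}

We then show that a state with the reflected entropies of a combination of Cat states is a cascade state. It follows that the span does not grow if one allows catalysts, separable operations, sublinear quantum communication, or negative exponents (Theorem \ref{equivalences}).

\subsection{Three parties and qubits}
For a tripartite state, the \emph{Markov gap} \cite{HPS} is
\[h=S_{AA^*}\big(\rho_{AB}^{1/2}\big)-S_A-S_B+S_{AB},\]
where $A^*$ is the second copy of $A$.

\begin{coro}\label{three}
A tripartite pure state is reversibly equivalent to a combination of GHZ states and EPR pairs if and only if its Markov gap is zero.
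\end{coro}

\begin{coro}\label{qubits}
A state with one qubit at each party lies in the span of the Cat states if and only if, up to local unitaries, it is a tensor product of states $\sqrt p\,\ket{0}^{\otimes T}+\sqrt{1-p}\,\ket{1}^{\otimes T}$ over the blocks $T$ of a partition of $M$. In particular, for $|M|\geq 3$ neither the $W$ state nor any other entangled Dicke state lies in the span.
\end{coro}

We do not classify the states outside the span. Our method also does not cover PPT operations, for which the case of the $W$ state was raised in \cite{IP}.

\subsection{Organization and conventions}
Section \ref{sec-reflection} proves Theorem \ref{conservation}. Section \ref{sec-variables} studies classical variables shared by several parties, and shows that cascade states lie in the span. Section \ref{sec-structure} proves the converse. The last section contains consequences and examples. Apart from standard facts on entropy and types, the one outside result in the proof of Theorem \ref{main} is the theorem of \cite{ZSSMZ}, stated below as Theorem \ref{zou}.

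Hilbert spaces are finite-dimensional and logarithms are to base $2$. A \emph{state} on $M$ is a unit vector $\psi\in\bigotimes_{i\in M}\CH_i$, and $m=|M|$. Its marginal on $X\subset M$ is $\rho_X$, with von Neumann entropy $S_X(\psi)$. For a bipartite state $\alpha$ we write $E(\alpha)$ for the entropy of either marginal. The letters $H$ and $I$ denote Shannon entropy and mutual information. Two states are \emph{locally isometric}, written $\psi\cong\phi$, if they have the same image under local isometries into common spaces. A state on a subset of $M$ is regarded as a state on $M$ by giving the other parties one-dimensional spaces. For $|T|\leq 1$ the symbol $\Gamma_T$ denotes a product state.

\section{Reflected entropies and asymptotic conversions}\label{sec-reflection}
\subsection{Asymptotic conversions}
A \emph{formal product} is an expression $\Psi=\bigotimes_a\psi_a^{\otimes x_a}$, with finitely many states $\psi_a$ on $M$ and real numbers $x_a\geq 0$. For real $n>0$ put $\Psi_n=\bigotimes_a\psi_a^{\otimes\lfloor nx_a\rfloor}$. A function $f$ of states that is additive under tensor products extends to formal products by $f(\Psi)=\sum_ax_af(\psi_a)$.

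For states $\psi$ and $\phi$ on $M$ define
\[F(\psi,\phi)=\sup\Big(\sum_K|\langle\phi,K\psi\rangle|^2\Big)^{1/2},\]
the supremum being over finite families of product operators $K=\bigotimes_iK_i$ with $\sum_KK^\dagger K\leq 1$. Every LOCC channel has Kraus operators of this form. For a fixed family, the displayed expression is a seminorm in each of $\psi$ and $\phi$, and it is at most $\|\psi\|\|\phi\|$.

\begin{defn}\label{conversion}
Let $\Psi$ and $\Phi$ be formal products.
\begin{itemize}
\item[(1)] Write $\Psi\to\Phi$ if, for every $\epsilon>0$ and all large $n$, some LOCC channel takes $\Psi_{(1+\epsilon)n}$ to within trace distance $\epsilon$ of $\Phi_n$. Write $\Psi\approx\Phi$ if $\Psi\to\Phi$ and $\Phi\to\Psi$.
\item[(2)] Write $\Psi\wto\Phi$ if $\limsup_{n\to\infty}\frac1n\log F(\Psi_n,\Phi_n)=0$.
\end{itemize}
\end{defn}

The relation $\to$ is transitive and compatible with tensor products.

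\begin{lem}\label{small}
Let $\kappa$ be a state on $M$ in a space of total dimension $N$. Then
\[N^{-1/2}F(\psi,\phi)\leq F(\psi,\phi\otimes\kappa)\leq F(\psi,\phi)\leq F(\psi\otimes\kappa,\phi)\leq N^{1/2}F(\psi,\phi).\]
\end{lem}
\begin{proof}
The two middle inequalities hold because discarding a system is a local operation and does not lower the fidelity. For the last one, expand $\kappa$ in a product basis. The absolute values of the coefficients sum to at most $N^{1/2}$, and each basis vector can be prepared locally. The first follows from the last, since $F(\psi,\phi)\leq F(\psi\otimes\kappa,\phi\otimes\kappa)$.
\end{proof}

Hence the upper limit in Definition \ref{conversion}.(2) is a continuous function of the exponents of $\Psi$ and $\Phi$. In particular $\Psi\to\Phi$ implies $\Psi\wto\Phi$. By teleportation, the same holds if the protocol may also transmit $o(n)$ qubits.

We use typical subspaces in the following form. Let $X\subset M$, $s=S_X(\Psi)$ and $\delta>0$. The \emph{typical projection} $P$ of $\Psi_n$ on $X$ is the spectral projection of its marginal for the interval $[2^{-n(s+\delta)},2^{-n(s-\delta)}]$. Its rank is at most $2^{n(s+\delta)}$. By Hoeffding's inequality, $\|\Psi_n-P\Psi_n\|$ decays exponentially in $n$.

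\begin{lem}\label{monotone}
If $\Psi\wto\Phi$, then $S_X(\Psi)\geq S_X(\Phi)$ for all $X\subset M$.
\end{lem}
\begin{proof}
Suppose $s=S_X(\Psi)<s'=S_X(\Phi)$, and put $\delta=(s'-s)/3$. Let $\psi'$ and $\phi'$ be the images of $\Psi_n$ and $\Phi_n$ under their typical projections on $X$. Consider the cut between $X$ and its complement. For a product operator $K$, the vector $K\psi'$ has Schmidt rank at most $2^{n(s+\delta)}$. The squared Schmidt coefficients of $\phi'$ are at most $2^{-n(s'-\delta)}$. Thus $|\langle\phi',K\psi'\rangle|^2\leq 2^{-\delta n}\|K\psi'\|^2$. Summing over $K$, we see that $F(\Psi_n,\Phi_n)$ decays exponentially.
\end{proof}

\subsection{Local overlaps}
Define the \emph{local overlap} of two states by
\[\Omega(\psi,\phi)=\max\Big\{\big|\big\langle\phi,\big(\textstyle\bigotimes_iC_i\big)\psi\big\rangle\big|\ :\ \|C_i\|\leq 1\Big\}.\]
It is symmetric, and $\Omega\leq F$. Every contraction has the form $W^\dagger V$ for two isometries $V,W$ into a common space. Therefore $\Omega(\psi,\phi)$ is also the largest modulus of an inner product of images of $\psi$ and $\phi$ under local isometries.

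\begin{prop}\label{overlap}
If $\Psi\wto\Phi$ and $S_i(\Psi)=S_i(\Phi)$ for all $i\in M$, then
\[\limsup_{n\to\infty}\frac1n\log\Omega(\Psi_n,\Phi_n)=0.\]
\end{prop}
\begin{proof}
Fix $\delta>0$ and write $s_i=S_i(\Psi)$. Let $P_i$ and $Q_i$ be the typical projections of $\Psi_n$ and $\Phi_n$ on the party $i$, and let $d_i\leq 2^{n(s_i+\delta)}$ be the rank of $P_i$. Put
\[\psi'=\big(\textstyle\bigotimes_iP_i\big)\Psi_n,\qquad\phi'=\big(\textstyle\bigotimes_iQ_i\big)\Phi_n.\]
These vectors are exponentially close to $\Psi_n$ and $\Phi_n$. So there are arbitrarily large $n$, and families of product operators with $\sum_KK^\dagger K\leq1$, such that
\[\sum_K|\langle\phi',K\psi'\rangle|^2\geq 2\cdot 2^{-\delta n}.\]

First we select one operator. Put $p_K=\|K\psi'\|^2$ and $q_K=\prod_i\Tr(K_iP_iK_i^\dagger)/d_i$. The number $q_K$ is the probability of $K$ on the input $\bigotimes_iP_i/d_i$, so $\sum_K(p_K+q_K)\leq2$. Hence some $K$ satisfies
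\[|\langle\phi',K\psi'\rangle|^2\geq2^{-\delta n}(p_K+q_K)>0.\]
Let $L_i$ be the positive multiple of $K_iP_i$ with $\Tr L_iL_i^\dagger=d_i$. Then the vector $v=(\bigotimes_iL_i)\Psi_n$ equals $K\psi'/\sqrt{q_K}$, and
\begin{equation}\label{branch}
|\langle\phi',v\rangle|^2\geq2^{-\delta n}(1+\|v\|^2).
\end{equation}

Next we remove the large singular values of $L_i$. Let $E_i$ be the spectral projection of $L_iL_i^\dagger$ for the eigenvalues exceeding $2^{4\delta n}$. Its rank is at most $2^{-4\delta n}d_i$. The marginal of $\phi'$ on $i$ has norm at most $2^{-n(s_i-\delta)}$, so $\|E_i\phi'\|^2\leq2^{-2\delta n}$. With $G=\bigotimes_i(1-E_i)$ we get from \eqref{branch}
\[|\langle\phi',(1-G)v\rangle|\leq\sqrt m\,2^{-\delta n}\|v\|\leq\sqrt m\,2^{-\delta n/2}\,|\langle\phi',v\rangle|.\]
For large $n$ it follows that $|\langle\phi',Gv\rangle|\geq\frac12 2^{-\delta n/2}$. The operators $Q_i(1-E_i)L_i$ have norm at most $2^{2\delta n}$. Therefore
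\[\Omega(\Psi_n,\Phi_n)\geq\tfrac12\,2^{-(2m+1/2)\delta n}\]
for arbitrarily large $n$. As $\delta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Reflections}
\begin{defn}
Let $\psi$ be a state on $M$.
\begin{itemize}
\item[(1)] Let $C\subset M$ and $K=M\setminus C$. The \emph{reflection} of $\psi$ in $C$ is the unit vector
\[R_C\psi=\rho_K^{1/2}\in\bigotimes_{i\in K}\CH_i\otimes\bigotimes_{i\in K}\overline{\CH_i}.\]
It is a state on $K\sqcup K^*$, where the mirror party $i^*$ holds $\overline{\CH_i}$.
\item[(2)] A map $M\to M'$ defines a \emph{merging}, in which each party of $M'$ receives the systems in its fiber.
\item[(3)] An \emph{operation} is a finite composite of reflections and mergings. A \emph{reflected entropy} is a function $\psi\mapsto S_X(O\psi)$, where $O$ is an operation and $X$ is a set of parties of its output. The real vector space spanned by these functions is denoted by $\CR(M)$.
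\end{itemize}
\end{defn}

An isometry acting on $C$ does not change $R_C\psi$. For an isometry $V$ acting on $K$ we have $R_C(V\psi)=(V\otimes\overline V)R_C\psi$. Operations commute with tensor products. Consequently every $f\in\CR(M)$ is additive, is invariant under local isometries, and vanishes on product states.

\begin{lem}\label{square}
We have $\Omega(R_C\psi,R_C\phi)\geq\Omega(\psi,\phi)^2$.
\end{lem}
\begin{proof}
After applying local isometries we may assume $|\langle\phi,\psi\rangle|=\Omega(\psi,\phi)$. Let $\rho$ and $\sigma$ be the two marginals on $K$. Uhlmann's theorem and H\"older's inequality give the known estimate (cf. \cite{ANSV})
\[|\langle\phi,\psi\rangle|\leq\|\rho^{1/2}\sigma^{1/2}\|_1\leq\|\rho^{1/4}\|_4\,\|\rho^{1/4}\sigma^{1/4}\|_2\,\|\sigma^{1/4}\|_4=\big(\Tr\rho^{1/2}\sigma^{1/2}\big)^{1/2}.\]
The trace on the right is $\langle R_C\phi,R_C\psi\rangle$.
\end{proof}

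\begin{proof}[Proof of Theorem \ref{conservation}]
By additivity we may absorb $\Upsilon$ into $\Psi$ and $\Phi$. Let $O$ be an operation containing $k$ reflections, and apply it to formal products factor by factor. Merging does not decrease $\Omega$, so Lemma \ref{square} gives
\[\Omega\big((O\Psi)_n,(O\Phi)_n\big)\geq\Omega(\Psi_n,\Phi_n)^{2^k}.\]
Since $\Omega$ is symmetric and at most $F$, Proposition \ref{overlap} shows that $O\Psi\wto O\Phi$ and $O\Phi\wto O\Psi$. By Lemma \ref{monotone}, $S_X(O\Psi)=S_X(O\Phi)$ for all $X$. Finally, if $\Psi\approx\Phi$, the one-party entropies agree by Lemma \ref{monotone}.
\end{proof}

For states $\psi_a$ and real numbers $x_a$ of any sign, we write
\[\psi\equiv\sum_ax_a\psi_a\qquad\text{if}\qquad f(\psi)=\sum_ax_af(\psi_a)\ \text{ for all }f\in\CR(M).\]
The sum on the left is formal and is not a superposition. This relation implies $O\psi\equiv\sum_ax_aO\psi_a$ for every operation $O$.

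\section{Shared variables and Cat states}\label{sec-variables}
\subsection{Extensions}
\begin{defn}
Let $\psi$ be a state on $M$, and let $T\subset M$ be non-empty.
\begin{itemize}
\item[(1)] A \emph{variable $Z$ known to $T$} consists of a projective measurement $(\Pi^i_z)_z$ on $\CH_i$ for each $i\in T$, such that $\psi_z=\Pi_z^i\psi$ is independent of $i$. Its law is $p(z)=\|\psi_z\|^2$.
\item[(2)] Given also a conditional law $q(y\mid z)$ of a new variable $Y$, the \emph{extension} of $\psi$ on $T$ is the state
\[\psi'=\sum_{z,y}\sqrt{q(y\mid z)}\ \psi_z\otimes\ket y^{\otimes T}.\]
\end{itemize}
\end{defn}

A cascade state is obtained from a product state by successive extensions, one for each $T$, in order of decreasing size. Suppose that two parties know $Z$, and that we attach to each $\psi_z$ a bipartite state $\chi_z$ shared by them. In Schmidt bases this is again an extension, with $H(Y\mid Z)=\sum_zp(z)E(\chi_z)$.

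\begin{prop}\label{extension}
If $\psi'$ is an extension of $\psi$ on $T$ and $c=H(Y\mid Z)$, then
\[\psi'\approx\psi\otimes\Gamma_T^{\otimes c}.\]
In particular $\psi'\equiv\psi+c\,\Gamma_T$.
\end{prop}
\begin{proof}
If $c=0$ or $|T|=1$, then $\psi'\cong\psi$ and there is nothing to prove. Otherwise fix $0<\delta<c/2$ and a large integer $n$. We carry out entanglement concentration coherently over the values of $Z^n$.

For each string $z^n$, divide the strings $y^n$ into classes according to their joint type with $z^n$. The probability $q^n(y^n\mid z^n)$ is constant on each class. Call a class \emph{good} if it has at least $2^{n(c-\delta)}$ elements and this probability is at least $2^{-n(c+\delta)}$. By the method of types \cite[Chapter 2]{CK}, the class of $Y^n$ is good with probability $1-o(1)$.

Put $k=\lfloor n(c-2\delta)\rfloor$ and $l=\lceil3\delta n\rceil+1$. Cut each good class into blocks of size $2^k$. This leaves out a proportion at most $2^{-\delta n}$ of the class. For a given $z^n$ there are at most $2^{n(c+\delta)-k}\leq2^l$ blocks. Label a string $y^n$ by its position $s\in\{0,1\}^k$ in its block and by an index $t\in\{0,1\}^l$ of the block. Each party in $T$ knows $z^n$, so it can carry out this relabelling by a local isometry. Since $q^n$ is constant on blocks, the relabelled state $\psi'^{\otimes n}$ is within $o(1)$ of
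\[\Gamma_T^{\otimes k}\otimes\xi,\qquad\xi=\sum_{z^n,t}\sqrt{r(t\mid z^n)}\ \psi_{z^n}\otimes\ket t^{\otimes T},\]
for some conditional law $r$. Here $\psi_{z^n}=\psi_{z_1}\otimes\cdots\otimes\psi_{z_n}$.

Fix $i\in T$. To turn $\xi$ into $\psi^{\otimes n}$, the other parties in $T$ measure their copies of $t$ in the Hadamard basis and announce the results. The party $i$ corrects the resulting signs. It then erases the unit vector $\sum_t\sqrt{r(t\mid z^n)}\ket t$ by a unitary controlled by $z^n$.

To turn $\psi^{\otimes n}\otimes\Gamma_T^{\otimes l}$ into $\xi$, the party $i$ prepares that vector under the control of $z^n$. It measures the sum modulo $2$ of $t$ and its share of $\Gamma_T^{\otimes l}$, and announces the result, which is uniformly distributed for all $z^n$ and $t$. Every party in $T$ adds the result to its share, and $i$ erases its duplicate of $t$.

Thus, with error $o(1)$, the state $\psi'^{\otimes n}$ yields $\psi^{\otimes n}\otimes\Gamma_T^{\otimes k}$ and is obtained from $\psi^{\otimes n}\otimes\Gamma_T^{\otimes(k+l)}$. Letting $\delta\to0$ proves the first assertion. The second follows from Theorem \ref{conservation}.
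\end{proof}

\begin{coro}\label{sufficient}
Let $P$ be a cascade law and $x_T=H(Z_T\mid Z_{>T})$. Then $\psi_P\approx\bigotimes_T\Gamma_T^{\otimes x_T}$ and $\psi_P\equiv\sum_Tx_T\Gamma_T$.
\end{coro}

\subsection{Triangle decompositions}
Let $M=A\sqcup B\sqcup C$, and replace the space of each of the three groups by the support of its marginal. A \emph{triangle decomposition} of $\psi$ for $(A,B,C)$ consists of orthogonal decompositions
\[\CH_A=\bigoplus_z\CH^z_{AB}\otimes\CH^z_{AC},\qquad\CH_B=\bigoplus_z\CH^z_{BA}\otimes\CH^z_{BC},\qquad\CH_C=\bigoplus_z\CH^z_{CA}\otimes\CH^z_{CB}\]
and an expression
\[\psi=\sum_z\sqrt{p(z)}\ \alpha_z\otimes\beta_z\otimes\gamma_z.\]
Here $p(z)>0$, and $\alpha_z\in\CH^z_{AB}\otimes\CH^z_{BA}$, $\beta_z\in\CH^z_{BC}\otimes\CH^z_{CB}$, $\gamma_z\in\CH^z_{CA}\otimes\CH^z_{AC}$ are states with invertible marginals. The index $z$ is a variable $Z$ known to each of the three groups. We call it the \emph{label} of the decomposition.

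\begin{thm}[{\cite[Theorem 4]{ZSSMZ}}]\label{zou}
The Markov gap
\[h(\psi)=S_{AA^*}(R_C\psi)-S_A(\psi)-S_B(\psi)+S_{AB}(\psi)\]
vanishes if and only if $\psi$ has a triangle decomposition for $(A,B,C)$.
\end{thm}

Besides $h$, we need two more elements of $\CR(M)$:
\[g(\psi)=S_A(\psi)+S_B(\psi)-S_{AB^*}(R_C\psi),\qquad e(\psi)=\tfrac12\big(S_A(\psi)+S_B(\psi)-S_C(\psi)-g(\psi)\big).\]
Their values on the Cat states of three parties are as follows.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$\psi$&$R_C\psi$&$h$&$g$&$e$\\\hline
$\Gamma_{ABC}$&$\Gamma_{ABA^*B^*}$&$0$&$1$&$0$\\
$\Gamma_{AB}$&$\Gamma_{AB}\otimes\Gamma_{A^*B^*}$&$0$&$0$&$1$\\
$\Gamma_{AC}$&$\Gamma_{AA^*}$&$0$&$0$&$0$\\
$\Gamma_{BC}$&$\Gamma_{BB^*}$&$0$&$0$&$0$
\end{tabular}
\end{center}
A state with a triangle decomposition is a cascade state of the three groups. So Corollary \ref{sufficient} gives
\begin{equation}\label{ge}
g(\psi)=H(Z),\qquad e(\psi)=\sum_zp(z)E(\alpha_z).
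\end{equation}
After merging into three groups, any $\Gamma_T$ becomes a product state or one of the states in the table. Hence $h(\Gamma_T)=0$, and Theorem \ref{zou} has the following consequence.

\begin{coro}\label{triangles}
If $\psi\equiv\sum_Tx_T\Gamma_T$, then $\psi$ has a triangle decomposition for every partition $(A,B,C)$ of $M$.
\end{coro}

\subsection{Copying a label}
For $m\geq4$ this corollary is far from characterizing the span (see \S\ref{example-phase}). We also need the joint entropies of the labels of different partitions. To reach them, we use reflections to hand a copy of a label to a new party. Reflection plays here the role that conditionally independent copying plays in \cite{ZY}.

\begin{prop}\label{copy}
Suppose $\psi\equiv\sum_Tx_T\Gamma_T$. Let $a,b\in M$ be distinct, let $C=M\setminus\{a,b\}$, and let $Z$ be the label of a triangle decomposition for $(\{a\},\{b\},C)$. Then the state
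\[\psi^Z=\sum_z\psi_z\otimes\ket z_D\]
on $M\sqcup\{D\}$ satisfies $\psi^Z\equiv\sum_Tx_T\Gamma_{T^+}$, where $T^+=T\cup\{D\}$ if $T\supsetneq\{a,b\}$ and $T^+=T$ otherwise.
\end{prop}
\begin{proof}
We first describe how to split a party. Consider any state with a triangle decomposition for $(\{a\},B,C)$. Reflect it in $\{a\}$, and merge $B^*$ into one party $a_1$ and $C^*$ into one party $a_2$. Let $\sigma_z$ be the marginal of $\alpha_z$ on $B$, and $\tau_z$ the marginal of $\gamma_z$ on $C$. Then
\[\rho_{BC}^{1/2}=\bigoplus_z\sqrt{p(z)}\ \sigma_z^{1/2}\otimes\proj{\beta_z}\otimes\tau_z^{1/2}.\]
The vectors $\sigma_z^{1/2}$ and $\alpha_z$ both purify $\sigma_z$, so they differ by a unitary on the purifying side. The same is true of $\tau_z^{1/2}$ and $\gamma_z$. Therefore, up to isometries on $a_1$ and on $a_2$, the new state is
\begin{equation}\label{split}
\sum_z\sqrt{p(z)}\ \alpha_z^{a_1B}\otimes\beta_z^{BC}\otimes\gamma_z^{Ca_2}\otimes\overline{\beta}_z^{\,a_1a_2},
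\end{equation}
and both $a_1$ and $a_2$ know $z$. The superscripts indicate who shares each factor. The individual parties in $B$ and $C$ are untouched.

Apply this to $\psi$ with $B=\{b\}$. The state \eqref{split} has a triangle decomposition for $(\{a_2\},\{b\},C\cup\{a_1\})$ with the same label. In it, the factor shared by $a_2$ and $b$ is trivial, and the factor shared by $b$ and $C\cup\{a_1\}$ is $\alpha_z\otimes\beta_z$. Now split $a_2$ into the mirror $D$ of $b$ and the mirror $a_3$ of $C\cup\{a_1\}$. By \eqref{split}, the party $a_3$ takes over everything that $a_2$ held. The party $D$ holds only $z$ and half of a state $\chi_z=\overline{\alpha_z\otimes\beta_z}$, which it shares with $a_3$.

Finally merge $a_1$ and $a_3$ into one party, called $a$ again. The factor $\overline\beta_z$ is now local to $a$ and can be erased under the control of $z$. We have constructed an operation $O$, depending only on $M,a,b$, such that
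\[O\psi\cong\sum_z\psi_z\otimes\ket z_D\otimes\chi_z^{aD}.\]

The right-hand side is an extension of $\psi^Z$ on $\{a,D\}$. By \eqref{ge}, the conditional entropy of this extension is
\[\sum_zp(z)\big(E(\alpha_z)+E(\beta_z)\big)=S_b(\psi)-g(\psi).\]
Let $f\in\CR(M\sqcup\{D\})$. By Proposition \ref{extension},
\[f(\psi^Z)=f'(\psi),\qquad\text{where}\quad f'=f\circ O-f(\Gamma_{\{a,D\}})\,(S_b-g)\in\CR(M).\]
This identity holds for every state on $M$ with a triangle decomposition for $(\{a\},\{b\},C)$. The state $\Gamma_T$ has one, whose label is its shared bit if $T\supsetneq\{a,b\}$ and is constant otherwise. Thus $f'(\Gamma_T)=f(\Gamma_{T^+})$, and
\[f(\psi^Z)=f'(\psi)=\sum_Tx_Tf'(\Gamma_T)=\sum_Tx_Tf(\Gamma_{T^+}).\qedhere\]
\end{proof}

\section{The structure of states in the span}\label{sec-structure}
In the first three subsections we fix a state $\psi$ on $M$ and real numbers $x_T$, for $|T|\geq2$, such that
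\[\psi\equiv\sum_Tx_T\Gamma_T.\]
After shrinking the local spaces, we assume that every one-party marginal is invertible.

\subsection{Pairs of parties}
By Corollary \ref{triangles}, we can fix for each pair $\{i,j\}$ a triangle decomposition for $(\{i\},\{j\},M\setminus\{i,j\})$. Denote its label by $Z_{ij}=Z_{ji}$. For a value $w$ of the label, denote the factor shared by $i$ and $j$ by $\alpha_{ij}^w\in\CH^w_{ij}\otimes\CH^w_{ji}$. Put
\[\CA_{ij}=\bigoplus_w\End(\CH^w_{ij})\otimes1\ \subset\ \End(\CH_i).\]

\begin{lem}\label{commute}
For distinct $i,j,k$, the algebras $\CA_{ij}$ and $\CA_{ik}$ commute.
\end{lem}
\begin{proof}
Let $t\in\CA_{ij}$ and $u\in\CA_{ik}$. The states $\alpha^w_{ij}$ have invertible marginals, so $t\psi=t'\psi$ for some operator $t'$ on $\CH_j$. Likewise $u\psi=u'\psi$ for some $u'$ on $\CH_k$. Then
\[tu\psi=u't\psi=u't'\psi=t'u\psi=ut\psi.\]
As $\rho_i$ is invertible, $tu=ut$.
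\end{proof}

These commuting $*$-algebras decompose the space of the party $i$ as
\[\CH_i=\bigoplus_{w=(w_j)_{j\neq i}}\Big(\bigotimes_{j\neq i}\CH_{ij}^{w_j}\Big)\otimes\CK_i^w,\]
with multiplicity spaces $\CK_i^w$ that may be zero. For each pair, $\psi$ is fixed by the projection $\sum_w\proj{\alpha^w_{ij}}\in\CA_{ij}\otimes\CA_{ji}$. It follows that
\begin{equation}\label{pairs}
\psi=\sum_\omega\psi_\omega,\qquad\psi_\omega=\sqrt{\mu(\omega)}\ \Big(\bigotimes_{\{i,j\}}\alpha_{ij}^{\omega_{ij}}\Big)\otimes\kappa_\omega.
\end{equation}
Here $\omega=(\omega_{ij})$ runs through the support of a probability distribution $\mu$, we write $\omega|_i=(\omega_{ij})_{j\neq i}$, and $\kappa_\omega$ is a unit vector in $\bigotimes_i\CK_i^{\omega|_i}$. The vectors $\psi_\omega$ are mutually orthogonal. We regard the labels $Z_{ij}$ as random variables with joint law $\mu$.

\subsection{Variables of larger sets}
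For a family $\CF$ of subsets of $M$, each of size at least $2$, put
\[x(\CF)=\sum_Ux_U,\]
where $U$ runs through the sets with $|U|\geq3$ that contain some member of $\CF$.

\begin{prop}\label{variables}
The labels $Z_{ij}$ extend to a family of functions $Z_T$ of $\omega$, for $|T|\geq2$, with the following properties.
\begin{itemize}
\item[(1)] For every $i\in T$, the variable $Z_T$ is a function of $\omega|_i$.
\item[(2)] For every family $\CF$ we have $H(Z_T:T\in\CF)=x(\CF)$.
\end{itemize}
\end{prop}
\begin{proof}
We treat the sets $T$ one at a time, in order of increasing size, and give a copy of $Z_T$ to a new party $D_T$. Let $\CE$ be the family of sets already treated. We maintain (1) and the relation
\begin{equation}\label{invariant}
\psi^\CE:=\sum_\omega\psi_\omega\otimes\bigotimes_{T\in\CE}\ket{Z_T(\omega)}_{D_T}\ \equiv\ \sum_Ux_U\Gamma_{U^\CE},
\end{equation}
where $U^\CE=U\cup\{D_T:T\in\CE,\ T\subset U\}$ if $|U|\geq3$, and $U^\CE=U$ if $|U|=2$. Taking the entropy of the parties $D_T$ with $T\in\CF$ on both sides of \eqref{invariant} gives (2) for all $\CF\subset\CE$.

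Suppose that the next set is a pair $\{i,j\}$. Each earlier label is known to some party outside this pair. Hence $\psi^\CE$ arises from $\psi$ by an isometry acting on the complement of $\{i,j\}$. The chosen triangle decomposition therefore persists, with the same label. Proposition \ref{copy} gives \eqref{invariant} for the enlarged family.

Suppose that the next set $T$ has at least three elements. Choose distinct $k_1,k_2,k_3\in T$, and put $T_s=T\setminus\{k_s\}$ and $X_s=Z_{T_s}$. A set that contains two of the $T_s$ contains the third. So (2) gives
\begin{equation}\label{markov}
I(X_1:X_2\mid X_3)=I(X_1:X_3\mid X_2)=I(X_2:X_3\mid X_1)=0.
\end{equation}
By Lemma \ref{double}, there is a variable $Z_T$ which is a function of $X_1$ and also of $X_2$, and given which $X_1$ and $X_2$ are independent. It satisfies (1), because $T=T_1\cup T_2$. Moreover
\[\psi^\CE=\sum_{y}\sqrt{\Pr(y)}\ \sum_{s_1,s_2}\sqrt{\Pr(s_1\mid y)\Pr(s_2\mid y)}\ \ket{s_1}_{D_{T_1}}\otimes\ket{s_2}_{D_{T_2}}\otimes v_{s_1,s_2}.\]
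Here $y,s_1,s_2$ run through the values of $Z_T,X_1,X_2$, and the $v_{s_1,s_2}$ are orthonormal vectors of the remaining parties. This is a triangle decomposition for $D_{T_1}$, $D_{T_2}$ and the rest, with label $Z_T$. The set $U^\CE$ strictly contains $\{D_{T_1},D_{T_2}\}$ exactly when $U\supset T$. Thus Proposition \ref{copy} again gives \eqref{invariant} for the enlarged family.
\end{proof}

\subsection{The amplitudes}
For a cascade law $P$ and a function $\theta$ on its support with values in $\mathbb R/2\pi\mathbb Z$, put
\[\psi_{P,\theta}=\sum_z\sqrt{P(z)}\ \mathrm e^{\mathrm i\theta(z)}\bigotimes_{i\in M}\ket{\,z|_i\,}.\]

\begin{prop}\label{amplitudes}
We have $\psi\cong\psi_{P,\theta}$ for some $\theta$ and some cascade law $P$ with $H(Z_T\mid Z_{>T})=x_T$ for all $|T|\geq2$.
\end{prop}
\begin{proof}
First we show that the multiplicity spaces play no role. The parties other than $i$ jointly know $\omega$. By \eqref{pairs},
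\[S_i(\psi)=H(\omega|_i)+\sum_{j\neq i}\sum_\omega\mu(\omega)E(\alpha_{ij}^{\omega_{ij}})+\sum_w\Pr(\omega|_i=w)\,S(\tau_i^w),\]
where $\tau_i^w$ is the average, given $\omega|_i=w$, of the marginal of $\kappa_\omega$ on $\CK_i^w$. The first term is $\sum_{U\ni i,\,|U|\geq3}x_U$ by Proposition \ref{variables}. By \eqref{ge} and the table preceding it,
\begin{equation}\label{epr}
\sum_\omega\mu(\omega)E(\alpha_{ij}^{\omega_{ij}})=x_{\{i,j\}}.
\end{equation}
On the other hand $S_i(\psi)=\sum_{U\ni i}x_U$. So every $\tau_i^w$ is pure, say the projection onto $u_i^w$. Consequently
\[\kappa_\omega=\mathrm e^{\mathrm i\theta(\omega)}\bigotimes_iu_i^{\omega|_i}\]
for some function $\theta$.

Next list the sets with $|T|\geq3$ in order of decreasing size. The predecessors of $T$ include its proper supersets, and every superset of a predecessor is a predecessor. By Proposition \ref{variables},
\begin{equation}\label{independence}
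H(Z_T\mid Z_U:U\text{ precedes }T)=x_T=H(Z_T\mid Z_{>T}).
\end{equation}
Thus $Z_T$ is conditionally independent of the earlier variables given $Z_{>T}$, and the variables with $|T|\geq3$ follow a cascade law. The same proposition gives
\begin{equation}\label{determined}
H(Z_{ij}\mid Z_{>\{i,j\}})=0.
\end{equation}
Hence $\omega|_i$ and $(Z_T)_{T\ni i,\,|T|\geq3}$ determine each other.

Finally write each $\alpha_{ij}^w$ in Schmidt form, and take the Schmidt index, in place of the label, as the variable of the set $\{i,j\}$. Given $\omega$ these indices are independent, and the law of each depends only on $\omega_{ij}$, hence only on $Z_{>\{i,j\}}$. Its conditional entropy is \eqref{epr}. With constant variables for the singletons, this gives the required cascade law.
\end{proof}

\subsection{The phases}
It remains to remove $\theta$. We do so by differencing in one party at a time, as in the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS}. In the induction the variables of singletons need not be constant.

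\begin{prop}\label{phases}
Let $P$ be a cascade law. If $\psi_{P,\theta}\equiv\psi_P$, then there are functions $\theta_i$ such that $\theta(z)=\sum_i\theta_i(z|_i)$ on the support of $P$. In particular $\psi_{P,\theta}\cong\psi_P$.
\end{prop}
\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Fix a party, called $1$, and write $z=(v,u,w)$ with
\[v=z_{\{1\}},\qquad u=(z_T)_{T\supsetneq\{1\}},\qquad w=(z_T)_{T\not\ni1}.\]
The cascade law factors as $P(u)P(v\mid u)P(w\mid u)$. The party $1$ holds $(v,u)$, and the others jointly know exactly $(u,w)$. Hence
\[S_1(\psi_{P,\theta})=H(u)+\sum_uP(u)\,E\Big(\sum_{v,w}\sqrt{P(v\mid u)P(w\mid u)}\ \mathrm e^{\mathrm i\theta(v,u,w)}\ket v\ket w\Big).\]
This equals $S_1(\psi_P)=H(u)$, so each bipartite state on the right is a product. Therefore
\[\theta(v,u,w)=\lambda(v,u)+\nu(u,w)\]
on the support of $P$, for some functions $\lambda$ and $\nu$.

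The marginal on $M\setminus\{1\}$ is now $\sum_uP(u)\proj{\xi_u}$, where the vectors
\[\xi_u=\sum_w\sqrt{P(w\mid u)}\ \mathrm e^{\mathrm i\nu(u,w)}\bigotimes_{j\neq1}\ket{\,u|_j,w|_j\,}\]
are orthonormal. Its square root is $\sum_u\sqrt{P(u)}\proj{\xi_u}$. Reflect in $\{1\}$ and merge each $j$ with $j^*$. Up to local isometries the result is
\[\sum_{u,w,w'}\sqrt{P(u)P(w\mid u)P(w'\mid u)}\ \mathrm e^{\mathrm i(\nu(u,w)-\nu(u,w'))}\bigotimes_{j\neq1}\ket{\,u|_j,w|_j,w'|_j\,}.\]
This is a state $\psi_{\tilde P,\tilde\theta}$ on $M\setminus\{1\}$. Indeed, for a non-empty $T\subset M\setminus\{1\}$ take $\tilde z_T=(u_{T\cup\{1\}},w_T,w'_T)$. The factor $p_{T\cup\{1\}}$ and the two factors $p_T$ multiply to a conditional law of $\tilde z_T$ given $\tilde z_{>T}$.

The same operation takes $\psi_P$ to $\psi_{\tilde P}$, so $\psi_{\tilde P,\tilde\theta}\equiv\psi_{\tilde P}$. By induction,
\begin{equation}\label{difference}
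\nu(u,w)-\nu(u,w')=\sum_{j\neq1}\tilde\theta_j(u|_j,w|_j,w'|_j)
\end{equation}
whenever $P(u)$, $P(w\mid u)$ and $P(w'\mid u)$ are positive.

For each $T\not\ni1$ and each value of $z_{>T}$, choose a default value of $z_T$ with $p_T(z_T\mid z_{>T})>0$. Given $u$, insert these defaults in order of decreasing $|T|$. This defines $w^\circ(u)$ with $P(w^\circ(u)\mid u)>0$. By downward induction, its component at $T$ depends only on the $u_U$ with $U\supset T$. So $w^\circ(u)|_j$ is a function of $u|_j$. Taking $w'=w^\circ(u)$ in \eqref{difference}, we obtain
\[\theta(v,u,w)=\big(\lambda(v,u)+\nu(u,w^\circ(u))\big)+\sum_{j\neq1}\tilde\theta_j\big(u|_j,w|_j,w^\circ(u)|_j\big).\]
The first term is a function of $z|_1$, and the term indexed by $j$ is a function of $z|_j$.
\end{proof}

\subsection{The classification}
The following statement contains Theorem \ref{main}.

\begin{thm}\label{equivalences}
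For a state $\psi$ on $M$, the following are equivalent.
\begin{itemize}
\item[(1)] $\psi\approx\bigotimes_T\Gamma_T^{\otimes x_T}$ for some $x_T\geq0$.
\item[(2)] There are formal products $\Delta,\Delta'$ of Cat states and a formal product $\Upsilon$, such that $\Psi=\psi\otimes\Delta'\otimes\Upsilon$ and $\Phi=\Delta\otimes\Upsilon$ have the same one-party entropies, and $\Psi\wto\Phi$ or $\Phi\wto\Psi$.
\item[(3)] $\psi\equiv\sum_Tx_T\Gamma_T$ for some real numbers $x_T$.
\item[(4)] $\psi\cong\psi_P$ for some cascade law $P$.
\end{itemize}
The numbers $x_T$, $|T|\geq2$, in $(1)$ and $(3)$ are unique, and they equal $H(Z_T\mid Z_{>T})$ for any $P$ as in $(4)$.
\end{thm}
\begin{proof}
The implication $(1)\Rightarrow(2)$ follows from Lemmas \ref{small} and \ref{monotone}, and $(2)\Rightarrow(3)$ is Theorem \ref{conservation}. Assume (3). Proposition \ref{amplitudes} gives $\psi\cong\psi_{P,\theta}$ with $H(Z_T\mid Z_{>T})=x_T$. By Corollary \ref{sufficient}, $\psi_P\equiv\sum_Tx_T\Gamma_T$. Hence $\psi_{P,\theta}\equiv\psi_P$, and Proposition \ref{phases} gives (4). The implication $(4)\Rightarrow(1)$ is Corollary \ref{sufficient}.

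The law in Proposition \ref{amplitudes} is built from the triangle decompositions of $\psi$ and from Lemma \ref{double}. These choices do not involve the values of the $x_T$. The $x_T$ are recovered as its conditional entropies, so they are unique. The last assertion now follows from Corollary \ref{sufficient}.
\end{proof}

\begin{remark}
The proof of $(3)\Rightarrow(4)$ uses only finitely many reflected entropies, and their list depends only on $m$. So the span is cut out by finitely many linear equations in single-copy quantities, uniformly in the local dimensions.
\end{remark}

\section{Irreversibility and examples}
\subsection{States outside the span}
Outside the span, a definite amount of entanglement is lost in each direction.

\begin{coro}
Suppose that $\psi$ is not locally isometric to a cascade state. Then there is $c>0$ such that, for every formal product $\Delta$ of Cat states,
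\begin{itemize}
\item[(1)] if $\Delta\to\psi$, then $\sum_iS_i(\Delta)\geq\sum_iS_i(\psi)+c$;
\item[(2)] if $\psi\to\Delta$, then $\sum_iS_i(\Delta)\leq\sum_iS_i(\psi)-c$.
\end{itemize}
\end{coro}
\begin{proof}
By Lemma \ref{monotone}, both statements hold with $c=0$. If (1) fails for every $c>0$, there is a sequence of such products $\Delta^{(k)}$, each convertible into $\psi$, with $\sum_iS_i(\Delta^{(k)})$ tending to $\sum_iS_i(\psi)$. Their exponents are bounded, so we may assume that they converge to those of a formal product $\Delta$. By Lemma \ref{small}, $\Delta\wto\psi$. Thus $S_i(\Delta)\geq S_i(\psi)$ for all $i$, and equality holds because the sums agree. This contradicts Theorem \ref{equivalences}. The proof of (2) is the same.
\end{proof}

Nor can such a state be brought into the span by adding another one.

\begin{coro}
If $\psi\otimes\phi$ lies in the span of the Cat states, then so do $\psi$ and $\phi$.
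\end{coro}
\begin{proof}
The Markov gap is additive and non-negative \cite{DF}. So $\psi$ and $\phi$ have triangle decompositions for all pairs of parties, and each has an expression \eqref{pairs}. Carry out Section \ref{sec-structure} for $\psi\otimes\phi$, using the tensor products of these decompositions. Each label is then a pair of independent variables, one from each factor.

The conditional informations in \eqref{markov} are non-negative and additive, so they vanish for each factor, and the variable given by Lemma \ref{double} is again such a pair. The same reasoning applies to the entropies $S(\tau_i^w)$, to the difference of the two conditional entropies in \eqref{independence}, and to \eqref{determined}. Hence $\psi\cong\psi_{P,\theta}$ and $\phi\cong\psi_{P',\theta'}$ for cascade laws $P$ and $P'$. By Proposition \ref{phases} applied to the product, $\theta(z)+\theta'(z')$ is a sum of local functions. Fixing $z'$ shows that $\theta$ is such a sum, and fixing $z$ shows the same for $\theta'$.
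\end{proof}

\subsection{Examples}
\subsubsection{Three parties}
By the Schmidt decomposition, a tripartite state is locally isometric to a cascade state exactly when it has a triangle decomposition. Thus Corollary \ref{three} follows from Theorems \ref{main} and \ref{zou}. The rates are given by \eqref{ge}.

For $W=(\ket{100}+\ket{010}+\ket{001})/\sqrt3$ we have, in terms of matrix units,
\[\rho_{AB}^{1/2}=\tfrac1{\sqrt3}\,E_{00}\otimes E_{00}+\tfrac1{\sqrt6}\big(E_{00}\otimes E_{11}+E_{11}\otimes E_{00}+E_{01}\otimes E_{10}+E_{10}\otimes E_{01}\big).\]
The marginal on $AA^*$ has eigenvalues $\frac16,\frac16,\frac{2+\sqrt3}6,\frac{2-\sqrt3}6$ and entropy $1.488\ldots$, while $S_A+S_B-S_{AB}=0.918\ldots$. So the Markov gap of $W$ is about $0.57$.

\subsubsection{Qubits}
\begin{proof}[Proof of Corollary \ref{qubits}]
The listed states are cascade states. Conversely, let $\psi_P$ have one-party marginals of rank at most $2$. Call $T$ \emph{active} if $|T|\geq2$ and $x_T>0$. The variables of singletons can be removed by local isometries. So can those of the other inactive sets, since they are functions of the variables of active supersets. The rank of $\rho_i$ is then the number of values taken by the active variables known to $i$.

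Suppose that $i$ lies in two active sets $T\neq U$, with $|U|\geq|T|$. Then $Z_U$ is not constant, and $H(Z_T\mid Z_U)\geq x_T>0$. The pair $(Z_U,Z_T)$ thus takes at least three values, which is impossible. So the active sets are disjoint. Their variables are therefore independent, and each takes two values. This is the required form.

In a state of this form, every two-party marginal is pure or separable. Consider the Dicke state of weight $k$, with $0<k<m$ and $m\geq3$. Its two-party marginal is proportional to
\[(m-k)(m-k-1)\proj{00}+k(m-k)\big(\ket{01}+\ket{10}\big)\big(\langle01|+\langle10|\big)+k(k-1)\proj{11}.\]
It is not pure. Its partial transpose has a negative eigenvalue, since $(m-k)(m-k-1)k(k-1)<k^2(m-k)^2$. So it is not separable either.
\end{proof}

\subsubsection{Four or more parties}\label{example-phase}
Let $Z_{\{1,2,3\}}$ and $Z_{\{1,2,4\}}$ be independent uniform bits. Let the parties $1$ and $2$ share in addition an EPR pair when both bits equal $1$, and a product state otherwise. The resulting cascade state is equivalent to
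\[\Gamma_{\{1,2,3\}}\otimes\Gamma_{\{1,2,4\}}\otimes\Gamma_{\{1,2\}}^{\otimes1/4},\]
although no non-constant variable is known to all four parties.

In the other direction, let $m\geq4$ and consider
\[\psi=2^{-m/2}\sum_{t\in\{0,1\}^M}(-1)^{t_1t_2\cdots t_m}\bigotimes_{i\in M}\ket{(t_k)_{k\neq i}}.\]
Any two parties together know all of $t$. So $\psi$ becomes locally isometric to a product of Cat states as soon as two parties are merged. In particular all its Markov gaps vanish. In \eqref{pairs} we can take $Z_{ij}=(t_k)_{k\neq i,j}$ and trivial $\alpha_{ij}$, so that $\theta(t)=\pi t_1\cdots t_m$. If $\psi$ were in the span, Propositions \ref{amplitudes} and \ref{phases} would express $\theta$ as a sum of functions each omitting one coordinate. The alternating sum of such a function over the cube is $0$, whereas that of $\theta$ is $\pi$ modulo $2\pi$. Hence $\psi$ is not in the span. Thus, for every $m\geq4$, the condition for $m$ parties does not follow from the conditions for fewer parties.

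\appendix
\section{A double Markov lemma}
The following is a form of the double Markovity property of Csisz\'ar and K\"orner \cite{CK}. We include the short proof.

\begin{lem}\label{double}
Let $X_1,X_2,X_3$ be random variables with finitely many values, any two of which are conditionally independent given the third. Let $Y$ be the conditional law of $X_3$ given $(X_1,X_2)$, regarded as a random variable. Then $Y$ is a function of each $X_s$, and $X_1,X_2$ are conditionally independent given $Y$.
\end{lem}
\begin{proof}
Since $X_3$ and $X_2$ are independent given $X_1$, the variable $Y$ is a function of $X_1$. By symmetry it is a function of $X_2$. Thus $H(Y\mid X_3)\leq I(X_1:X_2\mid X_3)=0$, and $Y$ is a function of $X_3$. By the definition of $Y$, the pair $(X_1,X_2)$ is independent of $X_3$ given $Y$. Therefore
\[I(X_1:X_2\mid Y)=I(X_1:X_2\mid Y,X_3)=I(X_1:X_2\mid X_3)=0.\qedhere\]
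\end{proof}

\end{document}
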